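# The Brjuno condition and the invariant circles of the standard map

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is conjectured that the standard map has an invariant circle of irrational rotation number $\omega$ for all small values of the parameter only if $\omega$ is a Brjuno number. In this paper, we prove this conjecture for every $\omega$ whose Brjuno series is not extremely lacunary. No regularity is assumed on the circles or on their dependence on the parameter. Moreover, for an arbitrary irrational $\omega$, we show that persistence of the circle forces the terms of the Brjuno series to tend to zero. The proof combines a lower bound for the splitting of separatrices of the semi-standard map at resonances of high order with potential theory in the complex parameter plane.

## 1. Introduction

Let $\omega\in\mathbb R\setminus\mathbb Q$, let $p_n/q_n$ be the convergents of its regular continued fraction $[a_0;a_1,a_2,\dots]$, and put
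$$\tau_n=\frac{\log q_{n+1}}{q_n},\qquad B_n=\sum_{j<n}\tau_j .$$
The number $\omega$ is a *Brjuno number* if $\sum\tau_n<\infty$. This condition is sufficient for the linearization of holomorphic germs [Brj71] and necessary for the quadratic polynomial [Yoc95]. Its necessity was recently extended to all polynomials and rational maps [DLZ26, Gey26]. Among the motivations for their study of Brjuno functions, Lee and Marmi [LM21] recall the Hamiltonian counterpart of Yoccoz's theorem: the conjecture that the same condition is optimal for the invariant circles of the standard family [Mac88, MS92]. This conjecture is our subject.

### 1.1. The critical function of the standard map

The *standard map* of the cylinder $(\mathbb R/2\pi\mathbb Z)\times\mathbb R$ is
$$F_K(x,y)=(x+y+K\sin x,\ y+K\sin x).$$
An *invariant circle* is a homotopically non-trivial invariant Jordan curve. By Birkhoff's theorem it is the graph of a Lipschitz function of $x$, see [Her83]. Its *rotation number* is $\lim x_j/(2\pi j)$ along any of its lifted orbits. The *critical function* is
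$$K_c(\omega)=\sup\{K_0\ge0:\ F_K\text{ has an invariant circle of rotation number }\omega\text{ for all }K\in[-K_0,K_0]\}.$$

Berretti and Gentile [BG01] proved that, for a Brjuno number, the Lindstedt series of the circle converges for small $|K|$. The circle then exists and is analytic, so $K_c(\omega)>0$. Davie [Dav94] had shown that this series diverges when $\omega$ is not a Brjuno number. However, divergence of a power series in $K$ does not prevent the circles from existing for real $K$. Indeed, $K_c$ is expected to be much larger than the radius of convergence near resonances, see [BG04].

In converse KAM theory one is usually free to choose the perturbation. Mather [Mat88] destroyed Liouville circles by smooth perturbations. Forni [For94] did so by analytic perturbations when $\limsup\tau_n>0$. Bounemoura [Bou19] destroyed the analytic conjugacy, while keeping the circle, for every non-Brjuno number. None of these constructions applies to a prescribed family. To our knowledge, no explicit arithmetic condition on an irrational $\omega$ was known to imply $K_c(\omega)=0$.

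### 1.2. Necessity of the Brjuno condition

**Theorem 1.** *Suppose that there are indices $n_1<n_2<\cdots$ such that*
$$\sum_i\tau_{n_i}=\infty\qquad\text{and}\qquad \tau_{n_i}\ge\frac1{\log q_{n_{i-1}}}\quad\text{for all large }i. \tag{1.1}$$
*Then $K_c(\omega)=0$: there are arbitrarily small real $K$ for which $F_K$ has no invariant circle of rotation number $\omega$.*

If $q_{n_{i-1}}$ is replaced by $q_{n_i}$ in (1.1), the hypothesis becomes exactly the failure of the Brjuno condition. Indeed, the terms with $\tau_n<q_n^{-1/2}$ have a finite sum. For the remaining indices $q_{n+1}\ge e^{\sqrt{q_n}}$, so the sum of $1/\log q_n$ over them is finite. Hence the terms with $\tau_n<1/\log q_n$ always have a finite sum.

Let $m_1<m_2<\cdots$ be the indices with $\tau_m\ge1/\log q_m$. We call $\omega$ *lacunary* if $\tau_{m_i}<1/\log q_{m_{i-1}}$ for infinitely many $i$. The numbers $q_{m_i}$ grow at least like a tower of exponentials. Thus $\omega$ is not lacunary if, for instance, $\tau_n\ge n^{-k}$ for some $k$ and all large $n$. Theorem 1 and [BG01] give at once the following statement.

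**Theorem 2.**

1. *If $\omega$ is not lacunary, then $K_c(\omega)>0$ if and only if $\omega$ is a Brjuno number. In that case the circles are analytic for small $K$.*
2. *For every irrational $\omega$, if $K_c(\omega)>0$ then $\tau_n\to0$.*

For example, if $a_{n+1}=\lceil\exp(q_n/(n\log^sn))\rceil$ for large $n$, then $K_c(\omega)>0$ exactly when $s>1$. We do not settle the whole conjecture: it remains open for the lacunary non-Brjuno numbers which have no subsequence satisfying (1.1).

The proof uses a complex parameter. Near a very good approximation $p_n/q_n$, the map is a rapidly forced pendulum, and an invariant circle of rotation number $\omega$ forces two of its separatrices almost to coincide. This obstruction also underlies [Mat88, For94]. Following Lazutkin [Laz84], see also [Gel99], we measure the splitting near a complex singularity. At $K=0$ it is then governed by the semi-standard map, and we bound it from below using the positivity exploited by Davie. Finally we carry this bound from $K=0$ to real $K\neq0$ by potential theory, a tool used for linearization problems in [Yoc95, PM01, BC11]. The persistence of the circle through the $n$th resonance costs an amount $c\tau_n$ of Dirichlet energy, while the total energy available is finite.

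The paper is organized as follows. In Section 2, we construct normal forms. In Section 3, we study the semi-standard map. Section 4 treats the separatrices, and Section 5 contains the proof of Theorem 1. Two standard averaging lemmas are proved in Appendix A.

## 2. Normal forms

In this section, we construct normal forms in complex strips and keep track of the loss of width. Throughout the paper, $C$ and $c$ are positive constants which do not depend on $n$ or on the parameter.

Put $K=-2\kappa$, with $\kappa\in\mathbb C$. Let $\langle t\rangle\in[-\frac12,\frac12)$ represent $t$ modulo $1$, and consider the Hamiltonian
$$H=\tfrac12y^2-2\kappa\cos(x-\langle t\rangle y).\tag{2.1}$$
Along an orbit, $x-\langle t\rangle y$ is constant on each interval $|t-j|<\frac12$. Hence $x_j=x(j)$ satisfies $x_{j+1}-2x_j+x_{j-1}=K\sin x_j$. The time-one map $T$ has first component $x+y+\frac K2\sin x$, and a vertical shear conjugates it to $F_K$.

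We use Hamiltonians $N(y)+f(x,y,t)$, holomorphic in $(x,y)$, and $1$-periodic and piecewise continuous in $t$. We always have $|N''-1|\le\frac12$. The *centre* $y_0$ is defined by $N'(y_0)=2\pi\omega$. For $f=\sum f_k(y,t)e^{ikx}$, we set
$$\|f\|_{w,\rho}=\sum_ke^{|k|w}\sup_{|y-y_0|<\rho,\ t}|f_k|,\qquad f^{\ge k_0}=\sum_{|k|\ge k_0}f_ke^{ikx}.$$
Each symplectic change of variables below consists of finitely many explicit averaging steps. It therefore does not depend on the strip in which it is estimated. It is holomorphic in $\kappa$, real for real $\kappa$, and preserves the periodicities and the symmetry $H(-x,y,-t)=H(x,y,t)$.

**Lemma 2.1.** *There is $c_*>0$ with the following property. Let $\delta,\rho\in(0,1]$, $k_0\ge1$ and $\Lambda>0$. Suppose that $\operatorname{dist}(k\omega,\mathbb Z)\ge k\rho$ for $0<k<k_0$, and that*
$$\|f\|_{w,\rho}\le\varepsilon,\qquad\vartheta:=\frac{\varepsilon}{\delta\rho^2}\le c_*,\qquad w^+:=w-\delta-\frac{\Lambda+1}{k_0}>0.$$
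*Then $\lceil\Lambda\rceil$ averaging steps transform $N+f$ into $N^++f^+$, where $|N^+-N|\le C\varepsilon$ for $|y-y_0|<\rho/2$ and, with respect to the new centre,*
$$\|f^+\|_{w^+,\rho/4}\le2e^{-\Lambda}\varepsilon,\qquad\|f^+-f^{\ge k_0}\|_{w^+,\rho/4}\le C\vartheta e^{-\Lambda}\varepsilon.$$
*In the coordinates $(x/\delta,y/\rho)$, the Jacobian matrix of the change of variables is within $C\vartheta$ of the identity.*

The proof is in Appendix A. Let
$$\rho_n=10^{-3n}q_n^{-2},\qquad\rho_n'=\frac{\rho_nq_n}{100\,q_{n+1}}.$$
We say that the normal form of *level $n$* has *width* $w>0$ if $\|f\|_{w,\rho_n}\le c_*\rho_n^2/q_n$. We start with (2.1), which has level $1$ and width $-\log|\kappa|-C$. Lemma 2.1 will be applied at most three times at each level $n$, always with $\delta=1/q_n$. Each application changes $N''$ by at most $Cc_*/q_n$. So $|N''-1|\le\frac12$ is preserved if $c_*$ is small.

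**Proposition 2.2.** *A normal form of level $n$ and width $w$ can be transformed into one of level $n+1$ and width $w-2\tau_n-Cq_n^{-1/2}$, if this number is positive.*

*Proof.* (a) Apply Lemma 2.1 with $k_0=q_n$, $\rho=\rho_n$ and $\Lambda=2\log(100q_{n+1})+1$. The width decreases by at most $2\tau_n+C/q_n$, and the perturbation becomes at most $c_*\rho_n'^2/q_n$.

(b) For $0<k<q_{n+1}/2$ we have $\operatorname{dist}(k\omega,\mathbb Z)\ge k/(2q_nq_{n+1})$, as one sees by separating the cases $q_n\mid k$ and $q_n\nmid k$. Apply the lemma with $k_0=q_{n+1}/2$, $\rho=\rho_n'$ and $\Lambda=3\log q_{n+1}+6$. We reach level $n+1$ with a further loss of at most $Cq_n^{-1/2}$. $\square$

We call $n$ *significant* if it is sufficiently large and $\tau_n\ge q_n^{-1/2}$. For such $n$ we write
$$p/q=p_n/q_n,\qquad p'/q'=p_{n-1}/q_{n-1},\qquad\bar q=q_{n+1},\qquad\tau=\tau_n.$$
Then $q\le(\log\bar q)^2$ and $\rho_n\ge q^{-C}$.

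Suppose that level $n$ has width $w>\tau/9$. Apply Lemma 2.1 with $k_0=q$, $\rho=\rho_n$ and $\Lambda_1=\frac1{10}\log\bar q$, obtaining $N^*+f^*$. Let $y^*$ satisfy $(N^*)'(y^*)=2\pi p/q$. We define the *resonant coefficient* and the *defect* by
$$R=\int_0^1f_q^*(y^*,t)e^{2\pi ipt}\,dt,\qquad\Pi=\frac1q\log\frac1{|R|}-w.\tag{2.2}$$
The lemma gives $|R|\le e^{-qw}$, so $\Pi\in[0,\infty]$.

**Proposition 2.3.** *Let $n$ be significant. The following statements hold whenever the resulting widths are positive.*

1. *Let $\frac13\log\bar q\le\Lambda\le2\log\bar q$, $\rho'=e^{-0.45\Lambda}$ and $w'=w-(\Lambda+5)/q$. The Hamiltonian can be transformed into*
$$N(y)+2R\cos(qx-2\pi pt)+f',\qquad\|f'\|_{w',\rho'}\le e^{-\Lambda}\bar q^{-1/20}.\tag{2.3}$$
2. *It can be transformed into a normal form of level $n+1$ and width*
$$w+\min(\Pi,\tau/40)-2\tau-Cq^{-1/2}.$$

*Proof.* (1) Apply Lemma 2.1 to $N^*+f^*$ with $k_0=q$, $\rho=\rho_n/4$ and $\Lambda-\Lambda_1$ in place of $\Lambda$. Here $\vartheta\le\bar q^{-1/10}$. In the strip of width $w'+1/q$, the new perturbation $f$ has norm at most $e^{-\Lambda}$ and differs from $(f^*)^{\ge q}$ by at most $e^{-\Lambda}\bar q^{-1/10}$.

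Let $[f]$ be the average of $f$ along the closed orbits of $\dot x=2\pi p/q$. It contains only harmonics $k\in q\mathbb Z$. Those of $f^*$ with $|k|\ge2q$ contribute at most $e^{-2\Lambda+\Lambda_1}$. The coefficients for $k=q$ and $k=-q$ agree by symmetry. The centre is within $\bar q^{-1/10}$ of $y^*$. Hence Cauchy's estimate in $y$ gives, on the disc of radius $2\rho'$,
$$\|[f]-2R\cos(qx-2\pi pt)\|\le q^Ce^{-\Lambda}\bar q^{-1/10}.$$

Now let $\chi$ solve $(\partial_t+\frac{2\pi p}q\partial_x)\chi=f-[f]$ with $[\chi]=0$. Then $\|\chi\|\le2qe^{-\Lambda}$. Since $|N'-2\pi p/q|\le C\rho'$ on our disc, the time-one flow of $\chi$ replaces $f$ by $[f]$ up to an error $q^Ce^{-\Lambda}(\rho'+e^{-\Lambda}/\rho')$. This proves (2.3).

(2) Take $\Lambda=(2-\frac1{40})\log\bar q$ and put $\varepsilon=c_*\rho_n'^2/q\ge q^{-C}\bar q^{-2}$. Then $\rho'\gg\rho_n'$ and $\|f'\|\le\varepsilon/2$. The whole perturbation in (2.3) has norm at most $\varepsilon$ in the strip of width $\min\big(w',\frac1q\log\frac{\varepsilon}{4|R|}\big)$. We conclude by step (b) of Proposition 2.2. $\square$

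**Lemma 2.4.** *Let $\kappa$ be real. Suppose that two real points satisfy $\Delta x>0$ and $|\Delta y|\le q\rho'\Delta x$ in the coordinates of (2.3) at time $0$. Then $\Delta x>0$ in the original coordinates.*

*Proof.* By the Jacobian estimate, each change of variables maps the cone $|\Delta y|\le(\rho/\delta)\Delta x$ into the cone with twice this slope. This also holds for the flow of $\chi$ above, with $\rho/\delta=q\rho'$. Along the construction, $\rho/\delta$ decreases by a factor of at least $4$ from one change to the next. So the cones are nested when we return to the original coordinates. $\square$

## 3. The semi-standard map

In this section, we compute the resonant coefficients at $\kappa=0$ and bound them from below.

All our widths have the form $-\log|\kappa|+O(1)$ near $\kappa=0$. Hence $\kappa^{-|k|}f_k$ is bounded, and the normal forms extend holomorphically to $\kappa=0$ in the variable $\zeta=\kappa e^{ix}$. In particular $R=\kappa^qr(\kappa)$ with $r$ holomorphic.

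At $\kappa=0$, (2.1) becomes $\frac12y^2-\zeta e^{-i\langle t\rangle y}$, and $T$ is the *semi-standard map*
$$\log\zeta_{j+1}-2\log\zeta_j+\log\zeta_{j-1}=-\zeta_j.$$
Only positive harmonics occur, so $N$ remains equal to $\frac12y^2$, and the changes of variables move $x$ and $y$ by $O(\zeta)$. An averaging step with cutoff $k_0$ raises the order of $f$ in $\zeta$ from $k$ to at least $\min(2k,k_0)$. Since $\Lambda_1\ge\log_2q$, we have $f^*=O(\zeta^q)$.

Let $D(\theta)=4\sin^2\pi\theta$. The formal orbits $\zeta_j=z_je^{v(z_j)}$, with $z_j=ze^{2\pi ij\alpha}$, are given by the Lindstedt series
$$v=\sum_{k\ge1}v_kz^k,\qquad ze^{v}=\sum_{k\ge1}b_kz^k,\qquad v_k=\frac{b_k}{D(k\alpha)}.\tag{3.1}$$
If $\alpha=P/Q$ in lowest terms, then $v_1,\dots,v_{Q-1}$ and $b(P/Q):=b_Q>0$ are well defined.

**Lemma 3.1.** *Let $(\zeta',y')$ be holomorphic coordinates near $(\zeta,y)=(0,2\pi P/Q)$, with $\zeta'/\zeta$ holomorphic and non-vanishing and $y'=y+O(\zeta)$. Put $\Delta_1=\log(\zeta'\circ T^Q/\zeta')$ and $\Delta_2=y'\circ T^Q-y'$. On the curve $\Delta_1=0$ we have*
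$$\Delta_2=iQ\,b(P/Q)\,\zeta^Q(1+O(\zeta)).$$

*Proof.* First take the original coordinates. The truncation of $v$ at order $Q-1$ gives a $Q$-periodic sequence which solves the recurrence up to the term $b_Qz^Q+O(z^{Q+1})$. The true orbit with the same initial data therefore has $\Delta_1=O(z^Q)$ and $\Delta_2=iQb_Qz^Q+O(z^{Q+1})$. On $\zeta=0$ we have $\partial_y\Delta_1=iQ$ and $\Delta_2\equiv0$. Hence
$$\Delta_2=iQb_Q\zeta^Q+O(\zeta^{Q+1})+O(\zeta)\Delta_1.$$
A change of coordinates of the stated kind multiplies the vector $(\Delta_1,\Delta_2)$ by a holomorphic matrix equal to $\left(\begin{smallmatrix}1&*\\0&1\end{smallmatrix}\right)$ at the base point. The assertion follows. $\square$

Take $P/Q=p/q$. If the perturbation is $O(\zeta^q)$, then integration of $\dot y$ gives $\Delta_2=-iq^2r(0)\zeta^q+O(\zeta^{q+1})$. Thus
$$r(0)=-b(p/q)/q,\tag{3.2}$$
and this coefficient is unchanged by all later averaging steps which keep the perturbation $O(\zeta^q)$.

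In the next lemma, the exact value of $m$ will be essential. Its proof uses the shifts of tree lines familiar from [BG01], together with convexity.

**Lemma 3.2.** *Let $p'/q'$ and $p/q$ be consecutive convergents with $q'<q$. Let $a\ge1$ be an integer, $P=ap+p'$ and $Q=aq+q'$. Then*
$$b(P/Q)\ge\frac cq\,a^{2q'/q-1}\,m^a\,b(p'/q'),\qquad m:=\frac{qQ^2\,b(p/q)}{8\pi^2}.$$
*Moreover $|\log b(p/q)|\le Cq\log(2q)$.*

*Proof.* Iteration of (3.1) gives
$$b_k=\frac1{k!}\sum_{\mathcal T}\prod_{e\in\mathcal T}\frac1{D(k_e\alpha)}.$$
Here $\mathcal T$ runs over the $k^{k-1}$ rooted trees on $\{1,\dots,k\}$, and $k_e$ is the number of vertices separated from the root by the edge $e$. The last assertion follows, since $16/q^2\le D\le4$ for the edges occurring in $b(p/q)$.

Let $\alpha=P/Q=p/q+\delta$, so that $|\delta|=1/(qQ)$. Delete the edges with $q\mid k_e$, and call the component of the root the *core*. A tree with a given core of at most $q$ vertices is obtained, in a unique way, by attaching subtrees of sizes $j_1q,\dots,j_lq$ to arbitrary vertices of the core. Put $V(X)=\sum_{j\le a}v_{jq}X^j$, and let $[X^j]$ denote a Taylor coefficient. We claim that
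$$b_{jq}\ge b(p/q)\,[X^{j-1}]e^{qV}\quad(1\le j\le a),\qquad b_Q\ge b(p'/q')\,[X^a]e^{q'V}.\tag{3.3}$$
We keep only the trees whose core has $q$, respectively $q'$, vertices. Their contributions would equal the right-hand sides if each edge of the core had the weight that it has in $b(p/q)$, respectively $b(p'/q')$. The function $-\log D$ is convex between consecutive integers. By Jensen's inequality, it suffices to check that the argument of $D$ stays in one such interval and has the right mean.

For the first inequality, fix the unrooted core and the subtrees. Choose the root and the attaching vertices uniformly and independently. Let $S$ be one side of a core edge, with $k$ vertices, and put
$$n_e=k+\sum_{i\text{ attached in }S}j_iq-jq\,\mathbf 1_{\{\text{root}\in S\}}.$$
Then $k_e=|n_e|$ and $D(k_e\alpha)=D(kp/q+n_e\delta)$. We have $|n_e\delta|<1/q$, and the mean of $n_e$ is $k+k(j-1)-jk=0$.

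For the second inequality, keep the root fixed and let $S$ be the side away from it. Again $|k_e\delta|<1/q$. The mean of $k_e$ is $kQ/q'$, so the mean of $kp/q+k_e\delta$ is $kp'/q'$. This proves (3.3).

We have $D(jq\alpha)\le(2\pi j/Q)^2$. The recurrence $(2\pi j/Q)^2W_j=b(p/q)[X^{j-1}]e^{qW}$ has the solution $W=-\frac2q\log(1-mX)$. By induction $v_{jq}\ge W_j$ for $j\le a$. Therefore $b_Q\ge b(p'/q')[X^a](1-mX)^{-2q'/q}$, which gives the result. $\square$

We deduce a version of Davie's bound [Dav94] with an error tending to zero.

**Lemma 3.3.** *Let $\gamma_n=q_n^{-1}\log b(p_n/q_n)-2B_n$. If $k$ is significant and $\gamma_k\le C$, then $\gamma_n\ge\gamma_k-C'q_k^{-1/2}$ for all $n>k$.*

*Proof.* We have $q_{n-1}(\tau_{n-1}+\tau_n)\le2\log q_{n+1}$. So Lemma 3.2 with $a=a_{n+1}$ gives, for large $n$,
$$\gamma_{n+1}\ge\frac{a_{n+1}q_n}{q_{n+1}}\gamma_n+\frac{q_{n-1}}{q_{n+1}}\gamma_{n-1}-C\frac{\log q_{n+1}}{q_{n+1}}.$$
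The two weights add up to $1$. Hence $\min(\gamma_n,\gamma_{n+1})\ge\min(\gamma_{n-1},\gamma_n)-Cq_{n+1}^{-1/2}$, and $\gamma_n$ is bounded below. At $n=k$ the second weight is at most $q_k^{-1/2}$, so $\gamma_{k+1}\ge\gamma_k-Cq_k^{-1/2}$. We conclude by summing the later errors. $\square$

## 4. Splitting of separatrices

In this section, we express the obstruction to an invariant circle by a superharmonic function of $\kappa$.

Fix a significant $n$ with $p/q<\omega$. Suppose that level $n$ has width $w(\kappa)>\tau/9$ on an open set $\Omega\ni0$, where $w+\log|\kappa|$ is continuous. Then the defect is a continuous function $\Pi:\Omega\to[0,\infty]$.

**Proposition 4.1.** *There is an absolute constant $\beta\in(0,10^{-3})$ with the following property. Suppose that*
$$\mathcal V=\{\kappa\in\Omega:\ w>(\tfrac25+\beta)\tau,\ \ \Pi<\beta\tau\}$$
*contains $0$. Then there is a locally Lipschitz superharmonic function $\Pi^*:\mathcal V\to[0,1]$ such that:*

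1. *$\Pi^*(0)\le q^{-1/5}$;*
2. *$\Pi^*(\kappa)=1$ if $\kappa\in\mathcal V$ is real, $w(\kappa)<(\frac25+3\beta)\tau$, and $F_{-2\kappa}$ has an invariant circle of rotation number $\omega$.*

### 4.1. The jump of the adiabatic invariant

Put $M=\lfloor\bar q^{1/5}\rfloor$ and $L=\log M$, so that $q\le CL^2$. We use (2.3) with $\Lambda=0.39\log\bar q$. Let $N'(y_*)=2\pi p/q$, and set
$$X=qx-2\pi pt,\qquad Y=q^2MN''(y_*)(y-y_*),\qquad\sigma=\frac t{qM},$$
$$\mu=q^4M^2N''(y_*)R,\qquad\xi=e^{iZ}=\mu e^{iX}.$$
Let $\mathcal D(r)=\{(Z,Y):|Y|<r,\ |\xi|<r^2,\ |\mu^2/\xi|<r^2\}$. On $\mathcal V$ we have
$$|\mu|\le M^{-4\beta},\qquad|\mu|e^{qw'}\ge c\,\bar q^{\,0.01-\beta},\qquad\rho'\ge M^{-0.9}.$$
Therefore, in the time $\sigma$, the Hamiltonian is
$$\mathcal H=\tfrac12Y^2+\xi+\mu^2/\xi+\mathcal E,\qquad|\mathcal E|\le M^{-1/6}\ \text{ on }\mathcal D(L^2).\tag{4.1}$$
Indeed, $f'$ contributes at most $q^C\bar q^{-1/25}$ to $\mathcal E$, and the cubic remainder of $N$ at most $L^C/M$.

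The function $\mathcal E$ is $1/M$-periodic in $\sigma$ and $2\pi q$-periodic in $Z$. The coordinate $Z$ is determined up to $2\pi\mathbb Z$. For each local determination, $\mathcal E$ is holomorphic in $\kappa\in\mathcal V$, including at $0$, because $\mu/\kappa^q$ does not vanish.

The next lemma is Neishtadt's averaging theorem [Nei84] in our setting, see Appendix A.

**Lemma 4.2.** *Let $1\le r\le L$. On $\mathcal D(2r)$, let $\mathcal H_0$ be autonomous with $|\mathcal H_0|\le20r^2$, and let $\mathcal E$ be $1/M$-periodic in $\sigma$ with $|\mathcal E|\le\varepsilon\le1$. A change of variables on $\mathcal D(r)$, $\varepsilon$-close to the identity, transforms $\mathcal H_0+\mathcal E$ into $J+O(e^{-cM/r})$, where $J$ is autonomous and $|J-\mathcal H_0|\le2\varepsilon$.*

Put $h=L^{-1/4}$. We apply the lemma first with $r=20/h$, obtaining $J_1$, and then to the result with $r=20$, obtaining $J$. Along orbits in $\mathcal D(10)$,
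$$|dJ/d\sigma|\le e^{-cM}.\tag{4.2}$$

The Hamiltonian is invariant under $X\mapsto X+2\pi q$ and $(X,t)\mapsto(X-2\pi p,t+1)$. Hence $J_1$ and $J$ are $2\pi$-periodic in $X$. By symmetry they are even in $X$. So $J$ has critical points near $Y=0$ on the lines $X=0$ and $X=\pi$. Their critical values
$$J_\pm(\kappa)=\pm2\mu+O(M^{-1/6})$$
are holomorphic on $\mathcal V$. At $\kappa=0$ we have $J=\frac12Y^2+O(\xi)$, and therefore $J_\pm(0)=0$.

For $\mu=\lambda^2/2$ with $\lambda>0$, the upper separatrix of $\frac12Y^2+2\mu\cos X$ is, in complex time $s$,
$$\xi=\mu\coth^2\frac{\lambda s}2,\quad Y=\frac{2i\lambda}{\sinh\lambda s};\qquad\text{for }\lambda=0,\quad\xi=\frac2{s^2},\quad Y=\frac{2i}s.\tag{4.3}$$
The real separatrix corresponds to $\operatorname{Im}\lambda s=\pi/2$.

Fix $c_0>0$ such that, for all small holomorphic time-periodic perturbations of $\frac12Y^2+\cos X$, the local invariant manifolds of the saddle are holomorphic graphs over $|X|<c_0$. Fix a large $A$ with $20e^{-A}<c_0$.

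**Lemma 4.3.** *If $\beta$ is small enough, orbits of (4.1) follow the solutions (4.3) along horizontal segments in the following sense.*

1. *Let $\lambda=0$, $|\operatorname{Re}s|\le2$ and $\frac1{4L}\le\operatorname{Im}s\le2$. For every $\kappa\in\mathcal V$, an initial error $O(M^{-\beta})$ remains below $M^{-\beta/2}$.*
2. *Let $\lambda^2/2=\mu\ge M^{-21\beta}$, $|\operatorname{Re}\lambda s|\le A+1$ and $\frac1{4L}\le\operatorname{Im}s\le\frac2\lambda$. An initial error $O(M^{-1/7})$ remains below $M^{-1/8}$.*

*Proof.* The variational equation along (4.3) has the form $\ddot u=O(|s|^{-2})u$ in both regions. Thus $|u|+|s||\dot u|$ grows at a rate of at most $C/|s|$. The propagators are therefore bounded by $L^C$ in the first case and by $(L/\lambda)^C$ in the second, with $C$ absolute. The error in the vector field is $O(M^{-1/6}+|\mu|^2)$ in the first case and $O(M^{-1/6})$ in the second. The second derivatives of the vector field are $O(L^2)$. Variation of constants gives both assertions. $\square$

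This fixes $\beta$. Let $|\operatorname{Re}s+1|<\frac12$, $\frac1{4L}<\operatorname{Im}s<2$ and $|E|<M^{-\beta}$. Choose a real time $\sigma_0$ and a determination of $-i\log(2/s^2)$. In the averaged coordinates there is a unique point with $Y=2i/s$, $J=E$ and $Z$ close to this determination. Follow its orbit from time $\sigma_0$ to time $\sigma_0+2$, and define
$$\Theta(\kappa;s,E)=J(\text{final point})-E.$$
By Lemma 4.3(1), the final point lies in $\mathcal D(10)$, and $\Theta$ is holomorphic with $|\Theta|\le1$. Cauchy's estimate gives
$$|\partial_E\Theta|\le M\quad\text{for }|E|\le M^{-\beta}/2.\tag{4.4}$$

Let $U$ be the disc $|s+1-i/L|\le1/(2L)$. Taking the supremum over $s\in U$, over $\sigma_0$ and over the determinations, we put
$$S_\pm(\kappa)=\frac1M\log\sup|\Theta(\kappa;s,J_\pm(\kappa))|.$$
By periodicity, this is a supremum over a compact family of holomorphic functions of $\kappa$. So $S_\pm\le0$ are subharmonic on $\mathcal V$, where we allow the value $-\infty$. They are locally Lipschitz where they are finite.

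### 4.2. Real parameters

**Lemma 4.4.** *There is $c_1>0$ such that $\min(S_+,S_-)\le-c_1$ at every $\kappa$ as in Proposition 4.1(2).*

*Proof.* Here $\mu$ is real and $|\mu|\ge M^{-21\beta}$. We treat the case $\mu=\lambda^2/2>0$ and estimate $S_+$. If $\mu<0$, translate $X$ by $\pi$ and use $S_-$.

In the variables $Y/\lambda$ and $\lambda\sigma$, (4.1) is an $O(M^{-1/7})$ perturbation of the fixed pendulum $\frac12Y^2+\cos X$. By the stable manifold theorem it has saddle periodic orbits near $X\in2\pi\mathbb Z$, whose local invariant manifolds are $O(M^{-1/7})$-close to those of the pendulum. For $T$, these orbits have rotation number $p/q$. We consider the saddles near $0$ and $2\pi$. The other consecutive pairs correspond to the other determinations of $Z$ and are treated in the same way.

*Step 1: the real separatrices.* Over a fixed compact subinterval of $(0,2\pi)$, and at each time, the unstable manifold of the first saddle and the stable manifold of the second are graphs $Y^u(X)$ and $Y^s(X)$. We claim that
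$$|Y^u-Y^s|\le e^{-M^2}.\tag{4.5}$$

Let $\Gamma$ be the invariant graph of $T$, and let $g$ be the lift of the induced circle map. By the twist property, an orbit below $\Gamma$ satisfies $x_{j+k}<g^k(x_j)$ for $k\ge1$, and every other orbit satisfies $x_{j+k}\ge g^k(x_j)$. Since $p/q<\omega$, we have $g^q(x)>x+2\pi p$ for all $x$. So the saddles lie below $\Gamma$, and hence so do their stable and unstable manifolds.

For $0\le a\le a_{n+1}$, the fraction $P/Q=(ap+p')/(aq+q')$ exceeds $\omega$. Thus $g^Q(x)<x+2\pi P$, and every orbit on these manifolds satisfies
$$x_{j+Q}<x_j+2\pi P.\tag{4.6}$$

Suppose that $Y^u-Y^s>e^{-M^2}$ somewhere. The corresponding orbit on the unstable manifold passes above the second saddle in a time $O(M^2/\lambda)$ and then follows the next upper separatrix. It goes from $X=\pi/2$ to $X=3\pi$ in a $\sigma$-time less than $M^3/2$, with $|Y|\le3\lambda$.

Since $X$ changes by $O(1/M)$ in $q$ iterates, there are integer times $j$ and $j+Q$, with $Q=aq+q'$ and $a\le M^4<a_{n+1}$, between which $X$ increases by more than $2\pi+1$. As $qP-pQ=1$, in the coordinates of (2.3) we get
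$$x(j+Q)-x(j)-2\pi P>1/q,\qquad|y(j+Q)-y(j)|\le1/M\le\rho'.$$
By Lemma 2.4 this contradicts (4.6). If instead $Y^s-Y^u>e^{-M^2}$, we follow backwards the orbit on the stable manifold and obtain the same contradiction. This proves (4.5).

*Step 2: continuation to complex time.* Fix $\sigma_0$, and let $s$ lie in the rectangle $|\operatorname{Re}\lambda s|<1$, $\frac1{4L}<\operatorname{Im}s<\frac2\lambda$. Let $o_s$ be the orbit which, at time $\sigma_0-A/\lambda$, lies on the local unstable manifold and has the same $X$ as the point $s-A/\lambda$ of (4.3).

By Lemma 4.3(2), at time $\sigma_0+A/\lambda$ this orbit is near the second saddle. Let $d(s)=Y-Y^s(X)$ at that time. The function $d$ is holomorphic and $|d|\le1$. On the line $\operatorname{Im}\lambda s=\pi/2$ the orbits are real, so $|d|\le e^{-M^2}$ there by (4.5). Seen from a point with $|\operatorname{Re}s|\le2$ and $\frac1{3L}\le\operatorname{Im}s\le1$, this line has harmonic measure at least $c\lambda/L$ in the lower part of the rectangle. At such points the two-constants theorem gives
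$$|d(s)|\le e^{-cM^2\lambda/L}\le e^{-M}.$$

The saddles are within $e^{-cM}$ of the critical points of $J$. Orbits on their local invariant manifolds converge to them exponentially at a rate $c\lambda$, in the appropriate time direction. So (4.2) gives $|J-J_+|\le e^{-cM}$ on these manifolds.

If $|\operatorname{Re}s+1|<\frac12$, the orbit $o_s$ stays in $\mathcal D(10)$ before time $\sigma_0$, and also between the times $\sigma_0+2$ and $\sigma_0+A/\lambda$. Hence $|J-J_+|\le e^{-cM}$ at both times $\sigma_0$ and $\sigma_0+2$. At time $\sigma_0$ we have $2i/Y=s+O(M^{-1/8})$, so these values cover $U$ by Rouché's theorem. With (4.4) we obtain $|\Theta(\kappa;\cdot,J_+)|\le e^{-cM}$ on $U$. $\square$

### 4.3. The parameter zero

**Lemma 4.5.** *We have $S_+(0)=S_-(0)\ge-2L^{-1/2}$.*

*Proof.* Let $\kappa=0$, and put
$$a=\lfloor e^{M/\sqrt L}\rfloor,\qquad P=ap+p',\qquad Q=aq+q',\qquad I_0=\frac{2\pi qM}Q.$$
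Suppose that the assertion fails. Then $|\Theta(s,0)|\le a^{-2}$ on $U$, for all $\sigma_0$ and all determinations. We will show that this makes $b(P/Q)$ too small.

As $M\to\infty$, the quantities $M$, $e^{Cq\log q}$, $e^{CM^{6/7}}$ and $e^{CM/L}$ are all $a^{o(1)}$. In particular $I_0=a^{-1+o(1)}$. On the other hand, $e^{-cMh}$ is smaller than every fixed power of $1/a$. We denote terms of this last kind by $O(a^{-\infty})$.

*Step 1: decay of the jump with the height.* We claim that
$$|\Theta(s,E)|\le a^{-2+o(1)}e^{-2\pi Mh}\qquad\text{for }s=-1+ih+O(M^{-1/7}),\quad|E|\le I_0^2.\tag{4.7}$$
By (4.4), $|\Theta(s,E)|\le a^{-2+o(1)}$ on $U$. Near $\operatorname{Im}s=1$ the whole orbit lies in $\mathcal D(10)$, so $|\Theta|\le e^{-cM}$ there.

Replace $s$ by the time coordinate of the flow of $J$ on $\{J=E\}$. It differs from $s$ by $O(M^{-1/7})$. Following the orbit for one period of the forcing gives
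$$\Theta(s+1/M,E)=\Theta(s,E)+O(e^{-cM}).$$
Now we use the residue formula
$$\Theta(s,E)=\oint\frac{M\,\Theta(s',E)}{e^{2\pi iM(s'-s)}-1}\,ds'$$
on the boundary of the rectangle $|\operatorname{Re}(s'-s)|\le\frac1{2M}$, $\frac1L\le\operatorname{Im}s'\le1$. The vertical sides cancel up to $O(e^{-cM})$, and the top contributes $O(e^{-cM})$. The bottom contributes at most $a^{-2+o(1)}e^{-2\pi Mh}$. Since $h\to0$, this proves (4.7).

*Step 2: linearizing coordinates.* We work after the first application of Lemma 4.2. The Hamiltonian is $J_1+O(a^{-\infty})$, where
$$J_1=\tfrac12Y^2+\xi\,(1+O(M^{-1/6}))$$
is holomorphic in $(\xi,Y)$. By (3.2) and the remark following it, $\partial_\xi J_1(0,0)=1+O(a^{-\infty})$.

Parametrize the level set $J_1=I^2/2$, for $|I|<1$, by $|Y|<10/h$. For the flow of $J_1$,
$$\dot Y=-i\xi\,\partial_\xi J_1=\tfrac i2(Y^2-I^2)\,G(Y,I),\qquad G=1+O(M^{-1/6}).$$
Differentiating at $\xi=0$ shows that $G=1$ at $Y=\pm I$. Therefore the integrand in
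$$\eta=\int_0^Y\frac{2(1-G)}{i(Y^2-I^2)G}\,dY$$
is holomorphic, and $\eta=O(M^{-1/7})$ by the maximum principle. The function
$$z=\frac{Y-I}{Y+I}\,e^{iI\eta}$$
satisfies $\dot z=iIz$ along the flow of $J_1$.

For $|z|<e^{-I_0h/2}$ and $|I-I_0|<a^{-4}$, this relation can be solved for $Y$ by contraction, with $|Y|\le5/h$. The ratio $z/\xi$ is holomorphic and does not vanish. The derivatives of the change $(Z,Y)\mapsto(\log z,I)$ and of its inverse are bounded by a fixed power of $a$. Thus the true flow satisfies
$$\frac{d\log z}{d\sigma}=iI+O(a^{-\infty}),\qquad\frac{dI}{d\sigma}=O(a^{-\infty}).\tag{4.8}$$
The same bounds hold for the derivatives of the errors on a slightly smaller domain.

At time $0$, in the coordinates of (4.1), we have $\xi=-q^3M^2b(p/q)\zeta^q$ by (3.2). At the point $\xi=0$, $I=I_0$, we have $z/\xi=-e^{iI_0\eta}\partial_\xi J_1/(2I_0^2)$. Hence, with $m$ as in Lemma 3.2,
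$$z/\zeta^q=m\,\exp O(I_0M^{-1/7})\quad\text{at this point.}\tag{4.9}$$

*Step 3: the displacement after $Q$ iterates.* These iterates take the $\sigma$-time $2\pi/I_0$. By (4.8), the equation $z\circ T^Q/z=1$ defines a holomorphic curve $I=I_0+O(a^{-\infty})$, parametrized by $z^{1/q}$ for $|z|\le e^{-I_0h}$. Let $\Psi=I\circ T^Q-I$ on this curve.

Apply Lemma 3.1 with $\zeta'=z^{1/q}$ and $y'=2\pi p/q+I/(q^2M)$. The leading term of $\Psi$ is $iq^2MQ\,b(P/Q)\zeta^Q$. Since $I_0Q/q=2\pi M$, Cauchy's inequality and (4.9) give
$$\max_{|z|=e^{-I_0h}}|\Psi|\ge a^{1-o(1)}\,b(P/Q)\,m^{-Q/q}\,e^{-2\pi Mh}.$$
By Lemma 3.2, $m=a^{2+o(1)}$ and $b(P/Q)m^{-Q/q}\ge a^{-1-o(1)}$. So some point $o$ of the curve with $|z|=e^{-I_0h}$ satisfies
$$|\Psi(o)|\ge a^{-o(1)}e^{-2\pi Mh}.\tag{4.10}$$

Choose $0\le j\le Q$ such that $T^jo$ has $z=e^{iI_0s}$ with $s=-1+ih+O(1/M)$. This point has $2i/Y=-1+ih+O(M^{-1/7})$ and $|J|\le I_0^2$, so (4.7) applies to it. After the first two units of $\sigma$-time, its orbit stays in $\mathcal D(10)$ until it reaches $T^{j+Q}o$. By (4.2) and (4.7),
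$$|J(T^{j+Q}o)-J(T^jo)|\le a^{-2+o(1)}e^{-2\pi Mh}.$$

On the other hand, in the coordinates $(\log z,I)$ the points $o$ and $T^Qo$ differ by $(0,\Psi)$. By (4.8), their images under $T^j$ differ by $(O(a\Psi),(1+o(1))\Psi)$. Near these images, $J-I^2/2$ and its first derivatives are $O(a^{-\infty})$. Hence
$$J(T^{j+Q}o)-J(T^jo)=(1+o(1))\,I_0\Psi(o).$$
We obtain $|\Psi(o)|\le a^{-1+o(1)}e^{-2\pi Mh}$, which contradicts (4.10). $\square$

*Proof of Proposition 4.1.* Put $\Pi^*=\min\big(1,-(S_++S_-)/c_1\big)$. Lemma 4.4 gives (2). Lemma 4.5 gives $\Pi^*(0)\le CL^{-1/2}\le Cq^{-1/4}$, and (1) follows. $\square$

## 5. Proof of Theorem 1

In this section, we assume that (1.1) holds and that $K_c(\omega)>0$, and we derive a contradiction.

Write $t_i=\tau_{n_i}$ and $\Lambda_i=\log q_{n_{i-1}}$. After discarding finitely many indices, every $n_i$ is significant and $t_i\ge1/\Lambda_i$. Moreover $\Lambda_i$ grows faster than any power of $i$.

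The symmetry $(x,y)\mapsto(-x,-y)$ allows us to replace $\omega$ by $-\omega$, which has the same denominators up to a shift of the index. We may therefore assume that
$$\sum_{i\in\mathcal I}t_i=\infty,\qquad\mathcal I=\{i:\ p_{n_i}/q_{n_i}<\omega\}.\tag{5.1}$$

### 5.1. A chain of superharmonic defects

We construct the normal forms using Proposition 2.3(2) at the levels $n_i$ and Proposition 2.2 at all other levels. Write the width and the defect at level $n_i$ as
$$w_i=-\log|\kappa|-2B_{n_i}-u_i,\qquad\Pi_i=u_i-g_i,\qquad g_i=\frac1{q_{n_i}}\log|r_i|-2B_{n_i}.$$
Here $\kappa^{q_{n_i}}r_i(\kappa)$ is the resonant coefficient, so $g_i$ is subharmonic. For any $\theta_i\in[0,t_i/40]$, the two propositions allow us to take
$$u_{i+1}=\max(g_i,\ u_i-\theta_i)+C_1q_{n_i}^{-1/2}.\tag{5.2}$$
The functions $g_i$ do not depend on the choice of the $\theta_i$. The following consequence of (5.2) is the main point of the construction:

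$(*)$ *Where $\Pi_i<\theta_i$, the function $u_{i+1}$ is harmonic, and hence $\Pi_{i+1}$ is superharmonic.*

First take $\theta_i=t_i/40$ and work near $\kappa=0$. The values $u_i(0)$ are bounded above, and $g_i(0)\le u_i(0)$. By (3.2), $g_i(0)=\gamma_{n_i}-q_{n_i}^{-1}\log q_{n_i}$. So Lemma 3.3 applies, and for any choice of the $\theta_i$ we get
$$\Pi_{i+1}(0)\le\max(0,\ \Pi_i(0)-\theta_i)+\tfrac12\varepsilon_{i+1},\qquad\varepsilon_i:=C_2e^{-\Lambda_i/2}.\tag{5.3}$$
Since $\sum t_i=\infty$, $\sum\varepsilon_i<\infty$ and $\Pi_i\ge0$, we have $\Pi_i(0)\le t_i/40$ infinitely often. Hence we can fix an arbitrarily large $i_0$ with $\Pi_{i_0}(0)\le\varepsilon_{i_0}/2$.

On a small disc about $0$, we may replace $u_{i_0}$ by the larger constant $g_{i_0}(0)+\varepsilon_{i_0}$. Then $\Pi_{i_0}$ is superharmonic. For $i\ge i_0$ we now use (5.2) with
$$\theta_i=\varepsilon_i^{1/4}.$$
The second condition in (1.1) gives $\theta_i<\beta t_i$. By (5.2) and (5.3),
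$$\Pi_i(0)\le\varepsilon_i,\qquad|u_{i+1}-u_i|\le\theta_i\qquad(i\ge i_0).\tag{5.4}$$
Each $u_i$ is locally the maximum of finitely many harmonic functions.

We next specify the domains. Put $\ell_i=\log|\kappa|+u_i$, $d_i=1/(2\Lambda_i)$ and $s_i^0=-2B_{n_i}-t_i/9$. Choose $s_{i_0}\le s_{i_0}^0$ so that $\Omega_{i_0}=\{\ell_{i_0}<s_{i_0}\}$ is relatively compact in the small disc above and lies in $\{2|\kappa|<K_c(\omega)\}$. Set
$$s_{i+1}=\min(s_i-d_i,\ s_{i+1}^0),$$
and let $\Omega_{i+1}$ be the component of $0$ in $\{\kappa\in\Omega_i:\ell_{i+1}<s_{i+1}\}$. Since $\theta_i\ll d_i$,
$$\Omega_{i+1}\subset\Omega_i':=\{\kappa\in\Omega_i:\ \ell_i<s_i-d_i/2\}\Subset\Omega_i.$$
On $\Omega_i$ we have $w_i>t_i/9$, so $\Pi_i$ and $u_{i+1}$ are defined there. By the maximum principle, each $\Omega_i$ is simply connected. Finally $\sum d_i<\infty$ and $s_{i+1}^0\le s_i^0-t_i$, so $s_i=s_i^0$ for all large $i$.

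**Lemma 5.1.** *The masses $\mathcal M_i=\int_{\Omega_i}\Delta\ell_i$ are bounded. Consequently, within $\Omega_i$,*
$$\int_{\{\ell_i=s\}}|\nabla\ell_i|\,|d\kappa|\le C\ \text{ for a.e. }s<s_i,\qquad\int_{\{s<\ell_i<s'\}}|\nabla\ell_i|^2\le C(s'-s).\tag{5.5}$$

*Proof.* The function
$$\max\Big(\ell_{i+1},\ \ell_i+\frac{10\theta_i}{d_i}\big(\ell_i-s_i+\tfrac12d_i\big)\Big)$$
is subharmonic on $\Omega_i$. By (5.4) it equals the first entry on $\Omega_{i+1}$ and the second entry near $\partial\Omega_i$. Hence $\mathcal M_{i+1}\le(1+10\theta_i/d_i)\mathcal M_i$, and the product of these factors converges. Green's formula and the coarea formula give (5.5). $\square$

### 5.2. Energy estimates

We use the logarithmic Caccioppoli inequality, as in [Mos61]. If $u>0$ is superharmonic and locally Lipschitz, and $\eta$ is Lipschitz with compact support in the domain of $u$, then
$$\int\eta^2|\nabla\log u|^2\le4\int|\nabla\eta|^2.\tag{5.6}$$
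It follows by testing $-\Delta u\ge0$ against $\eta^2/u$.

Define
$$\varphi_i(x)=\min\Big(1,\ \frac{\log^+(x\,\varepsilon_i^{-1/2})}{\log\varepsilon_i^{-1/4}}\Big),\qquad\phi_i=\varphi_i(\Pi_i),\qquad\Phi_i=\max_{i_0\le j\le i}\phi_j,$$
with $\Phi_{i_0-1}=0$. Thus $\phi_i=0$ where $\Pi_i\le\varepsilon_i^{1/2}$, and $\phi_i<1$ exactly where $\Pi_i<\theta_i$. Let
$$G_i=\{\kappa\in\Omega_i':\ \Phi_{i-1}\le\tfrac12+\tfrac1i\}.$$
These sets decrease with $i$.

**Lemma 5.2.** *For all $i\ge i_0$, we have $\int_{G_i}|\nabla\phi_i|^2\le i^{-2}$.*

*Proof.* We argue by induction. Let $\eta$ be the product of two piecewise linear cutoffs. The first is a function of $\Phi_{i-1}$, passing from $1$ to $0$ between $\frac12+\frac1i$ and $\frac12+\frac1{i-1}$. The second is a function of $\ell_i$, passing from $1$ to $0$ between $s_i-d_i/2$ and $s_i-d_i/4$.

Then $\eta=1$ on $G_i$. The support of $\eta$ is compact in $\Omega_i$ and lies in every $G_j$ with $j<i$. Almost everywhere $|\nabla\Phi_{i-1}|^2\le\sum_{j<i}|\nabla\phi_j|^2$. So the induction hypothesis and (5.5) give
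$$\int|\nabla\eta|^2\le C(i^4+\Lambda_i).$$
By $(*)$, the function $\Pi_i$ is superharmonic near this support. Applying (5.6) to $\min(\Pi_i,1)+\varepsilon_i^{1/2}$, we obtain
$$\int_{G_i}|\nabla\phi_i|^2\le\frac{C(i^4+\Lambda_i)}{\Lambda_i^2}.$$
The constant does not depend on $i_0$, so this is at most $i^{-2}$ if $i_0$ is large. $\square$

Now let $i\in\mathcal I$ be so large that $s_i=s_i^0$. The set
$$\Omega_i^*=\{\kappa\in\Omega_i:\ w_i>(\tfrac25+\beta)t_i\}$$
is contained in $\Omega_i'$. Proposition 4.1 provides a function $\Pi_i^*$, which is defined on $\Omega_i^*\cap\{\Phi_i<1\}$ and satisfies $\Pi_i^*(0)\le\varepsilon_i$. Consider the band
$$\mathcal B_i=\{\kappa\in\Omega_i:\ (\tfrac25+2\beta)t_i<w_i<(\tfrac25+3\beta)t_i\}$$
and the locally Lipschitz function
$$\psi_i=\min\big(\tfrac12,\ \max(\Phi_i,\varphi_i(\Pi_i^*))\big),$$
understood to equal $\frac12$ wherever $\Phi_i\ge\frac12$.

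We repeat the proof of Lemma 5.2 for $\Pi_i^*$. This time we cut off in $\Phi_i$ between $\frac12$ and $\frac12+\frac1i$, and in $w_i$ between $(\frac25+2\beta)t_i$ and $(\frac25+\frac32\beta)t_i$. Since $1/t_i\le\Lambda_i$, the energy of $\varphi_i(\Pi_i^*)$ on $\mathcal B_i\cap\{\Phi_i\le\frac12\}$ is at most $i^{-2}$. Therefore
$$\int_{\mathcal B_i}|\nabla\psi_i|^2\le i^{-2}+\sum_{j\le i}\int_{\mathcal B_i\cap G_j}|\nabla\phi_j|^2.$$
On $\mathcal B_i$ we have $w_{i+1}\le w_i-2t_i+\theta_i<0$. So $\mathcal B_i\subset\Omega_i\setminus\Omega_{i+1}$, and the bands are disjoint. By Lemma 5.2,
$$\sum_i\int_{\mathcal B_i}|\nabla\psi_i|^2<\infty.\tag{5.7}$$

### 5.3. The energy of a band

It remains to show that each term in (5.7) is at least $ct_i$. On $\Omega_i^*$, put
$$\chi=\min\Big(1,\ \sum_{j=i_0}^i\varepsilon_j^{-1/2}\Pi_j+\varepsilon_i^{-1/2}\Pi_i^*\Big),$$
with $\chi=1$ where $\Pi_i\ge\theta_i$. This function is continuous. Where $\chi<1$, we have $\Pi_j<\theta_j$ for all $j\le i$, so every summand is superharmonic by $(*)$. Hence $\chi$ is superharmonic on all of $\Omega_i^*$. By (5.4),
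$$\chi(0)\le2\sum_{j\ge i_0}\varepsilon_j^{1/2}<1.$$

The values of $\ell_i$ on $\mathcal B_i$ form an interval of length $\beta t_i$. For $s$ in this interval, let $D_s$ be the component of $0$ in $\{\ell_i<s\}$. It is simply connected and relatively compact in $\Omega_i^*$, so $\partial D_s$ is connected. We find two points on $\partial D_s$.

- By the minimum principle, there is a point where $\chi<1$. At this point $\psi_i=0$.
- The boundary $\partial D_s$ meets the real axis. At such a point, $F_{-2\kappa}$ has an invariant circle of rotation number $\omega$, because $2|\kappa|<K_c(\omega)$. Either $\Phi_i\ge\frac12$ there, or Proposition 4.1(2) applies and $\Pi_i^*=1$. In both cases $\psi_i=\frac12$.

For almost every $s$, the set $\partial D_s$ is rectifiable. The Cauchy–Schwarz inequality and (5.5) then give
$$\frac14\le\Big(\int_{\partial D_s}|\nabla\psi_i|\,|d\kappa|\Big)^2\le C\int_{\partial D_s}\frac{|\nabla\psi_i|^2}{|\nabla\ell_i|}\,|d\kappa|.$$
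Integrating in $s$ and using the coarea formula, we obtain
$$\int_{\mathcal B_i}|\nabla\psi_i|^2\ge c\,t_i.$$
With (5.7), this gives $\sum_{i\in\mathcal I}t_i<\infty$, which contradicts (5.1). Theorem 1 is proved. $\square$

## Appendix A. Proof of Lemmas 2.1 and 4.2

We use the usual estimates for Lie series, see for instance [Pös93]. If the width is reduced by $\delta$ and the radius by $\rho$, then the $l$-fold Poisson bracket of $g$ with $\chi$ has norm at most $l!\,(C\|\chi\|/(\delta\rho))^l\|g\|$.

*Proof of Lemma 2.1.* Suppose that before the $\nu$th step the Hamiltonian is $N+f$ with $\|f\|\le\varepsilon_\nu$, where $\varepsilon_1=\varepsilon$. Let $\bar f=\int_0^1f_0\,dt$, and solve
$$\partial_t\chi+N'\partial_x\chi=f-f^{\ge k_0}-\bar f,$$
with $\chi^{\ge k_0}=0$ and $\int_0^1\chi_0\,dt=0$. As long as $|N'-2\pi\omega|\le2\rho$, the arithmetic hypothesis gives $|\operatorname{Im}kN'|\le1$ and $|e^{ikN'}-1|\ge c\rho$ for $0<|k|<k_0$. Hence $\|\chi\|\le C\varepsilon_\nu/\rho$.

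Reduce the width by $\delta/(2\nu^2)$ and the radius by $\rho/(4\nu^2)$. The time-one flow of $\chi$ transforms the Hamiltonian into $N+\bar f+f^{\ge k_0}$, plus a remainder of norm at most $C\vartheta_\nu\varepsilon_\nu$, where $\vartheta_\nu=\nu^4\varepsilon_\nu/(\delta\rho^2)$. Reduce the width further by $1/k_0$. This multiplies the norm of every harmonic with $|k|\ge k_0$ by at most $e^{-1}$. So we may take
$$\varepsilon_{\nu+1}=(e^{-1}+C\vartheta_\nu)\varepsilon_\nu.$$

For small $c_*$, induction gives $\varepsilon_{\nu+1}\le2e^{-\nu}\varepsilon$ and $\sum\nu^2\vartheta_\nu\le C\vartheta$. The norm $\varepsilon_\nu'$ of the difference between the current perturbation and the initial $f^{\ge k_0}$ satisfies $\varepsilon_2'\le C\vartheta_1\varepsilon_1$ and
$$\varepsilon_{\nu+1}'\le e^{-1}\varepsilon_\nu'+C\vartheta_\nu\varepsilon_\nu.$$
Hence $\varepsilon_{\nu+1}'\le C\vartheta e^{-\nu}\varepsilon$. The total changes of $N$ and $N'$ are $O(\varepsilon)$ and $O(\varepsilon/\rho)$. This preserves the condition on $N'$ and moves the centre by $O(\vartheta\rho)$. By Cauchy's estimates, the scaled Jacobian matrix of the $\nu$th step is within $C\nu^2\vartheta_\nu$ of the identity. We stop after $\lceil\Lambda\rceil$ steps. $\square$

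*Proof of Lemma 4.2.* On $\mathcal D(3r/2)$ we have $|\partial_Y\mathcal H_0|\le Cr$ and $|\partial_Z\mathcal H_0|\le Cr^2$. We perform $k=\lfloor c'M/r\rfloor$ steps. At the $\nu$th step, the remainder has size $\varepsilon_\nu$. We add its time average to the autonomous part. We remove the rest by the flow of its primitive $\chi$ in $\sigma$ with zero mean, which satisfies $|\chi|\le2\varepsilon_\nu/M$.

We lose $\delta_\nu=c(\nu^{-2}+k^{-1})$ in $Z$ and $r\delta_\nu$ in $Y$. Cauchy's estimates give
$$\varepsilon_{\nu+1}\le\frac{C\varepsilon_\nu}M\Big(\frac r{\delta_\nu}+\frac{\varepsilon_\nu}{r\delta_\nu^2}\Big)\le\frac{\varepsilon_\nu}2,$$
provided that $c'$ is small and $M$ is large. The derivative bounds on the autonomous part persist, because $\sum\varepsilon_\nu/\delta_\nu\le C$. The total displacement is $O(\varepsilon/M)$, and the final remainder is at most $2^{-k}\varepsilon$. $\square$
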